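\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[text={16cm,22cm},centering]{geometry}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\renewcommand{\d}{\delta}
\renewcommand{\k}{\kappa}
\renewcommand{\l}{\lambda}
\renewcommand{\o}{\omega}
\newcommand{\s}{\sigma}
\newcommand{\es}{\varnothing}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sii}{{\Sigma_1^1}}
\newcommand{\Dii}{{\Delta_1^1}}
\newcommand{\ISO}{\operatorname{ISO}}
\newcommand{\dlo}{{\operatorname{DLO}}}
\newcommand{\EM}{\operatorname{EM}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\stp}{\operatorname{stp}}
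\newcommand{\rest}{{\restriction}}
\newcommand{\ind}{\downarrow}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\swapnumbers
\newtheorem*{Thm*}{Theorem}
\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Fact}[Thm]{Fact}

\newenvironment{claim}[1]{\par\medskip\noindent\textbf{Claim #1.}}{\par}
\newenvironment{proofOf}[1]{\par\smallskip\noindent\textbf{Proof of Claim #1.}\def\claimno{#1}}
{\hspace*{\fill}\mbox{$\square_{\,\text{Claim \claimno}}$}\par\medskip}

\title{$\Sii$-complete Isomorphism Relations on the Generalized Baire Space in ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Let $\k$ be any uncountable cardinal with $\k^{<\k}=\k$. We prove in ZFC that every $\Sii$ equivalence
  relation on $\k^\k$ reduces continuously to the isomorphism of dense linear orders of size $\k$.
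  The same holds for the models of every countable complete theory which is unstable, has OTOP, or is
  superstable with DOP.

  The remaining non-classifiable theories are strictly stable, and for one of them completeness is known to
  fail consistently. We show that for another one, a theory of torsion-free abelian groups with NDOP and
  NOTOP, completeness is a theorem of ZFC.
\end{abstract}

Key words: generalized Baire space, Borel reducibility, classification theory.

\vspace{5pt}

2020 MSC: 03E15, 03C45, 03C55.

\section*{Introduction}

Fix an uncountable cardinal $\k=\k^{<\k}$. The isomorphism relation $\ISO(\k,T)$ on the models of size $\k$
of a countable complete theory $T$ is a $\Sii$ equivalence relation on a Borel subset of $2^\k$. Friedman,
Hyttinen and Kulikov \cite{FHK} connected its complexity to Shelah's dividing line between the classifiable
theories (superstable, NDOP and NOTOP) and all the others. The highest complexity it can have is to be
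$\Sii$-complete. This never happens for countable structures, but Hyttinen and Kulikov found that it can
happen for uncountable ones. Below, $\dlo$ is the theory of dense linear orders without end points and
$T_{\o+\o}$ is their theory of $\o+\o$ refining equivalence relations. The latter is strictly stable
(stable and not superstable), NDOP and NOTOP.

\begin{Thm*}[\cite{HK}]
  Assume $V=L$ and $\k=\l^+$. If $\l$ is regular, then $\ISO(\k,\dlo)$ is $\Sii$-complete.
  If $\l^\o=\l$, then $\ISO(\k,T_{\o+\o})$ is $\Sii$-complete.
\end{Thm*}

\begin{Thm*}[\cite{HK}]
  Assume $\k^{<\k}=\k=\l^+$, $\l^{<\l}=\l$ and $2^\k=\k^+$. In some ${<}\k$-closed $\k^+$-c.c.\ forcing
  extension, $\ISO(\k,T_{\o+\o})$ is not $\Sii$-complete.
\end{Thm*}

Later completeness theorems for isomorphism also rest on additional hypotheses. Hyttinen, Kulikov and Moreno
\cite{HKM} proved that $\ISO(\k,\dlo)$ is complete if $\k$ is weakly compact, and that in $L$, for suitable $\k$,
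every $\ISO(\k,T)$ is $\Dii$ or complete. Fernandes, Moreno and Rinot \cite{FMR} isolated a forceable diamond
principle which can take the place of $V=L$. Moreno \cite{Mor} forced the dichotomy for inaccessible $\k$ and for
$\k=\l^+=2^\l$ with $2^{2^\o}\le\l=\l^{\o_1}$. For these successor cardinals he also proved the conjecture
from \cite{FHK} that classifiable theories reduce to non-classifiable ones. For inaccessible $\k$, Feldman and
Moreno \cite{FM} reduced the theories with fewer than $\k$ models to the unstable and the superstable
non-classifiable theories. Bi-embeddability is complete in ZFC \cite{CMM,Cal}, but it was left open in \cite{HKM}
whether ZFC proves that any isomorphism relation is. We show that it does.

\begin{Thm*}
  Let $\k^{<\k}=\k>\o$. If $T$ is unstable, has OTOP, or is superstable with DOP, then every $\Sii$
  equivalence relation is continuously reducible to $\ISO(\k,T)$.
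\end{Thm*}

Thus three of the four kinds of non-classifiable theories are complete at every $\k$, including $\k=\o_1$
under CH. By the second theorem quoted above, ZFC cannot prove this for all theories of the fourth kind, the
strictly stable ones. It does prove it for some of them: we give an example with NDOP and NOTOP. We do not
determine exactly which strictly stable theories are provably complete. In particular we do not know whether
all those with DOP are.

The proof linearizes the tree of witnesses to a $\Sii$ equivalence relation. Several of its ingredients have
predecessors. Shelah \cite{Sh836} and Havlin and Shelah \cite{HS} built equivalent non-isomorphic models from systems of
free groups acting by translations. For weakly compact $\k$, Shelah and V\"ais\"anen \cite{SV} realized the number
of classes of a $\Sii$ equivalence relation as a number of isomorphism types. Passing from an equivalence
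relation to a free abelian group is familiar from the countable case, see \cite{FLR}.
Turning trees into linear orders, and recovering stationary sets from average types in Ehrenfeucht-Mostowski
models, follows Hyttinen and Tuuri \cite{HT} and Shelah \cite{ShE59}. The models for DOP are a variant of those in
\cite[Ch.~X]{Sh}. The last section uses ladders as in \cite{Sh74} and algebraically independent $p$-adic integers
as in \cite{Cor}.

\section{The Isomorphism Relation of Dense Linear Orders}

In this section we fix the terminology, represent an arbitrary $\Sii$ equivalence relation by labelled trees, and
convert these into linear orders.

\begin{Def}
  Throughout, $\k$ is uncountable and $\k^{<\k}=\k$. Hence $\k$ is regular and $2^\o\le\k$. The basic open subsets
  of $\k^\k$ are the sets $\{x\mid s\subset x\}$ for $s\in\k^{<\k}$. An intersection of fewer than $\k$ open sets is open.
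  A subset of $(\k^\k)^n$ is $\Sii$ if it is the projection of a closed subset of $(\k^\k)^{n+1}$, and $\Dii$ if its
  complement is $\Sii$ too.

  Theories are first-order, countable and complete, and have infinite models. Functions are coded by their graphs.
  A fixed enumeration of the atomic statements about elements of $\k$ lets each $\eta\in2^\k$ code a structure
  $\A_\eta$ with domain $\k$, and $\ISO(\k,T)$ is isomorphism on the codes of models of $T$. It is $\Sii$.

  A \emph{reduction} of $E$ to $E'$ is a map $F$ with $xEy\iff F(x)E'F(y)$. A $\Sii$ equivalence relation is
  \emph{$\Sii$-complete} if every $\Sii$ equivalence relation has a Borel reduction to it. All the reductions
  constructed below are continuous.
\end{Def}

We prove the following, in ZFC:
\begin{itemize}
\item $\ISO(\k,\dlo)$ is $\Sii$-complete. (Theorem~\ref{thm:DLO})
\item If $T$ is unstable, has OTOP, or is superstable with DOP, then $\ISO(\k,T)$ is $\Sii$-complete.
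  (Theorem~\ref{thm:Main})
\item ($\k>2^\o$) If $T$ is not strictly stable, then $\ISO(\k,T)$ is $\Dii$ or $\Sii$-complete, according to whether
  $T$ is classifiable or not. (Corollary~\ref{cor:Gap})
\item There is a strictly stable NDOP, NOTOP theory of abelian groups whose isomorphism relation is $\Sii$-complete.
  (Lemma~\ref{lem:Tp} and Theorem~\ref{thm:Groups})
\end{itemize}

For a ring $R$, let $R^{(X)}$ be the free $R$-module with basis $\{[x]\mid x\in X\}$. The finite set of those $x$
whose coefficient in $g\in R^{(X)}$ is non-zero is denoted by $\supp g$.

By a \emph{tree} we mean a sequence of sets $(t_\a)_{\a<\k}$, regarded as pairwise disjoint, with restriction maps
$u\mapsto u\rest\a$ from $t_\b$ to $t_\a$ for $\a\le\b$, such that $u\rest\b=u$ for $u\in t_\b$ and
$(u\rest\a)\rest\g=u\rest\g$. We write $\hgt u=\b$ if $u\in t_\b$. A \emph{branch} is a sequence $b$ with
$b(\a)\in t_\a$ and $b(\b)\rest\a=b(\a)$ for all $\a\le\b<\k$. Extending the restriction maps linearly makes
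$(\Q^{(t_\a)})_{\a<\k}$ a tree as well. The next lemma is the point at which the theory departs from the case $\k=\o$.

\begin{Lemma}\label{lem:Finite}
  Let $g$ be a branch of $(\Q^{(t_\a)})_{\a<\k}$. There are finitely many branches $b_i$ of $(t_\a)_{\a<\k}$ and rationals
  $q_i$, $i<n$, such that $g(\a)=\sum_{i<n}q_i[b_i(\a)]$ for all $\a$, and $\supp g(\a)=\{b_i(\a)\mid i<n\}$ for all
  large $\a$.
\end{Lemma}
\begin{proof}
  If $\a\le\b$, every element of $\supp g(\a)$ is the restriction of an element of $\supp g(\b)$. So the natural
  numbers $|\supp g(\a)|$ are non-decreasing in $\a$. As $\k$ is regular and uncountable, they are constant from some
  $\a_0$ on. For $\a_0\le\a\le\b$, restriction is therefore a bijection from $\supp g(\b)$ to $\supp g(\a)$, and it preserves
  coefficients. Each element of $\supp g(\a_0)$ thus determines a branch, and these are the~$b_i$.
\end{proof}

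For the rest of the paper fix a $\Sii$ equivalence relation $E$. Adding the diagonal, we may assume that its domain is
all of $\k^\k$. Fix a closed $W\subset(\k^\k)^3$ such that $xEy\iff\exists z\,(x,y,z)\in W$.

\begin{Def}\label{def:U}
  Let $W_\a=\{(x\rest\a,y\rest\a,z\rest\a)\mid(x,y,z)\in W\}$, and put
  $$U_\a=\Q^{(W_\a)},\qquad H_\a=\Q^{(\k^\a)}.$$
  Let $U$ be the tree $(U_\a)_{\a<\k}$. It has $\k$ nodes. Define linear maps $\partial\colon U_\a\to H_\a$ by
  $\partial[(r,s,t)]=[r]-[s]$. For $x\in\k^\k$ the \emph{$x$-label} of $u\in U_\a$ is
  $$\ell_x(u)=[x\rest\a]+\partial u\in H_\a.$$
  Labels commute with restrictions, and $\ell_x(u)$ depends only on $u$ and $x\rest\hgt u$. The zero vectors
  $0_\a\in U_\a$ form a branch with $\ell_x(0_\a)=[x\rest\a]$. The \emph{translation} by a branch $g$ of $U$ is the map
  $u\mapsto u+g(\hgt u)$. It is an automorphism of the tree $U$.
\end{Def}

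\begin{Lemma}\label{lem:Labels}
  Let $x,y\in\k^\k$.
  \begin{itemize}
  \item[(a)] If $xEy$, there is a translation $\theta$ with $\ell_y(\theta u)=\ell_x(u)$ for all $u\in U$.
  \item[(b)] If $U$ has a branch $g$ with $\ell_y(g(\a))=[x\rest\a]$ for unboundedly many $\a$, then $xEy$.
  \end{itemize}
\end{Lemma}
\begin{proof}
  (a) Take $(x,y,z)\in W$ and translate by $g(\a)=[(x\rest\a,y\rest\a,z\rest\a)]$. This works because
  $\partial g(\a)=[x\rest\a]-[y\rest\a]$.

  (b) Since $W$ is closed, the branches of $(W_\a)_{\a<\k}$ come from elements of $W$. By Lemma~\ref{lem:Finite} there
  are $(x_i,y_i,z_i)\in W$ and $q_i\in\Q$, $i<n$, such that
  $$[x\rest\a]-[y\rest\a]=\partial g(\a)=\sum_{i<n}q_i\big([x_i\rest\a]-[y_i\rest\a]\big)$$
  for unboundedly many $\a$. Taking $\a$ so large that restriction to $\a$ is injective on the finite set of sequences
  involved, we get $[x]-[y]=\sum_{i<n}q_i([x_i]-[y_i])$ in $\Q^{(\k^\k)}$. Apply the linear functional which maps
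  $[v]$ to $1$ if $vEx$ and to $0$ otherwise. The right side goes to $0$, because $x_iEy_i$. Hence $[y]$ goes to $1$.
\end{proof}

So $xEy$ holds exactly when the labelled trees $(U,\ell_x)$ and $(U,\ell_y)$ are isomorphic. We now move this
information into the cuts of a linear order, in a form which will survive the passage to other theories.

\begin{Def}
  A non-empty linear order $J$ is \emph{thick} if it has no end points and there are uncountably many points between
  any two. Let $\bar J$ be its Dedekind completion with two end points added. In the order topology $\bar J$ is compact,
  its intervals are connected, and $J$ is dense in it. A \emph{small gap} is a point of $\bar J\setminus J$ with a
  neighbourhood base of size $<\k$. Let $S\subset\k$ be a set of limit ordinals.
  \begin{itemize}
  \item $S$ is \emph{visible} in $J$ if there are a cub $C\subset\k$ and a continuous strictly monotone
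    $c\colon C\to\bar J$ such that $c(\d)$ is not a small gap for any $\d\in S\cap C$.
  \item $S$ is \emph{strongly visible} in $J$ if $J$ has a strictly increasing sequence $(i_\a)_{\a<\k}$ such that for
    every $\d\in S$ the point $\sup_{\a<\d}i_\a$ is not in $J$ and is the infimum of a strictly decreasing
    $\k$-sequence from $J$.
  \end{itemize}
\end{Def}

A strongly visible set is visible, as witnessed by $c(\d)=\sup_{\a<\d}i_\a$. We will use the standard fact that two
continuous strictly increasing maps from cubs into $\bar J$ with the same supremum agree on a cub, and likewise for
decreasing maps.

\begin{Lemma}\label{lem:Orders}
  There are a linear order $J^*$ of size $\k$, thick suborders $J_x\subset J^*$ of size $\k$ and sets
  $S(x)\subset\k$, for $x\in\k^\k$, such that
  \begin{itemize}
  \item[(a)] if $xEy$, then $J_x\cong J_y$,
  \item[(b)] $S(x)$ is strongly visible in $J_x$,
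  \item[(c)] if $S(x)$ is visible in $J_y$, then $xEy$,
  \item[(d)] for each $j\in J^*$ the set $\{x\mid j\in J_x\}$ is clopen.
  \end{itemize}
\end{Lemma}
\begin{proof}
  Make $\Lambda=\Q^{(\k)}$ an ordered group by calling a vector positive if the coefficient of the largest element
  of its support is positive. For $\d<\k$ the subgroup $\Lambda_\d=\Q^{(\d)}$ is convex and has size $<\k$. Hence
  bounded subsets of $\Lambda$ have size $<\k$. The vectors $[\d]/n$, $0<n<\o$, are coinitial among the elements
  above $\Lambda_\d$.

  Let $K_\a=\{u\in U_\a\mid u\rest\b=0_\b\text{ for all }\b<\a\}$. If $\d$ is a limit ordinal, then $K_\d$ is trivial,
  because the finitely many elements of a support have distinct restrictions to some $\b<\d$. Order each $K_\a$ by
  fixing a linear isomorphism with $\Lambda$ or with some $\Lambda_\d$. If $|K_\a|=\k$, then $K_\a\cong\Lambda$.

  For $u\in U$ let $u^-$ be the sequence $(u\rest\a)_{\a\le\hgt u}$ followed by $-\infty$, and let $u^+$ be the same
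  sequence followed by $+\infty$. Order the set $U^\pm$ of these sequences lexicographically. Here, if the first
  difference is between two nodes $v,v'\in U_\a$, then $v'-v\in K_\a$, and $v$ comes first if $v'-v$ is positive.
  Translations preserve the order of $U^\pm$. Let $J^*=U^\pm\times\Lambda\times\R$, ordered lexicographically.

  Fix pairwise disjoint stationary sets $S_s$ of limit ordinals, $s\in\k^{<\k}$, with $\min S_s>\dom s$, and put
  $S(x)=\bigcup_{\a<\k}S_{x\restriction\a}$. Call $u\in U$ \emph{$x$-marked} if there is $s$ with
  $$\hgt u\in S_s\quad\text{and}\quad\ell_x(u\rest\dom s)=[s].$$
  Let $J_x$ consist of those $(w,q,r)\in J^*$ for which either $q=0$, or $w=u^-$ for an $x$-marked~$u$. The points of $J_x$
  with first coordinate $w$ form the \emph{block} of $w$, a copy of $\R$ or of $\Lambda\times\R$. Since $J_x$ is a sum
  of copies of $\R$, it is thick. Whether $u$ is $x$-marked depends only on $x\rest\hgt u$, which gives (d).
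  The translation of Lemma~\ref{lem:Labels}(a) carries the $x$-marked nodes onto the $y$-marked nodes, which gives (a).

  Let $I_u\subset J_x$ be the convex set consisting of the blocks of all $w\in[u^-,u^+]$. It contains the blocks of $v^\pm$
  if $u$ is a restriction of $v$, and is disjoint from them otherwise. For a branch $b$ of $U$ let
  $l^b_\a=\inf I_{b(\a)}$ and $r^b_\a=\sup I_{b(\a)}$, computed in $\bar J_x$.

  \begin{claim}{1}
    The sequence $l^b$ is strictly increasing, $r^b$ is strictly decreasing, and both are continuous. Let $\d$ be a
    limit ordinal. Then $r^b_\d$ is a small gap and $l^b_\d\notin J_x$. If $b(\d)$ is $x$-marked, then $l^b_\d$ is the
    infimum of a strictly decreasing $\k$-sequence from $J_x$. Otherwise it is a small gap.
  \end{claim}
  \begin{proofOf}{1}
    The blocks of $b(\a)^-$ and $b(\a)^+$ lie on the two sides of $I_{b(\a+1)}$, so the sequences are strictly monotone.
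    As $K_\d$ is trivial, $\bigcap_{\a<\d}I_{b(\a)}=I_{b(\d)}$, which gives continuity. The points $l^b_\d$ and $r^b_\d$
    are not in $J_x$, because each point of $J_x$ is interior to its block. From outside $I_{b(\d)}$ both are approached
    by sequences of length $\d<\k$. From inside they are approached through the blocks of $b(\d)^-$ and $b(\d)^+$.
    Finally, $\R$ has countable cofinality and coinitiality, while $\Lambda\times\R$ has coinitiality $\k$.
  \end{proofOf}

  For (b) take the branch $b(\a)=0_\a$ and any $i_\a$ in the block of $0_\a^-$. Then $\sup_{\a<\d}i_\a=l^b_\d$ for
  limit $\d$, and $0_\d$ is $x$-marked for all $\d\in S(x)$. So Claim 1 applies.

  For (c) we work in $J_y$. Let $c\colon C\to\bar J_y$ witness that $S(x)$ is visible. Since $S(x)$ is stationary,
  $$\text{there is no cub on which all values of $c$ are small gaps.}\eqno(*)$$
  For $\d\in C$ pick $j_\d\in J_y$ strictly between $c(\d)$ and the next value of $c$. The sequence $(j_\d)$ is strictly
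  monotone and has the same limit as $c$. Let $B$ be the set of those $u$ for which $I_u$ contains a tail of $(j_\d)$.
  It is closed under restrictions and has at most one node on each level.

  \begin{claim}{2}
    $B$ meets every level of $U$.
  \end{claim}
  \begin{proofOf}{2}
    Let $\a$ be the first level it misses. By regularity $\bigcap_{u\in B}I_u$ (all of $J_y$, if $\a=0$) contains a tail
    of $(j_\d)$. Let $V$ be the set of nodes of level $\a$ all of whose proper restrictions are in $B$. It is empty or a
    coset of $K_\a$. The intersection consists of the ordered sum $\sum_{v\in V}I_v$ and, if $B$ has a last node $u$, the
    blocks of $u^-$ and $u^+$. One of these convex pieces contains a tail. No $I_v$ with $v\in V$ contains one, and neither
    does a copy of $\R$, since $\k$ is uncountable. So the piece is either a block $\Lambda\times\R$, or it is
    $\sum_{v\in V}I_v$ and $|V|=\k$.

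    In both cases the piece has the form $\sum_{q\in\Lambda}Y_q$, where the $Y_q$ are non-empty and none of them contains
    a tail. The sequence then meets $\k$ many $Y_q$, so it is cofinal or coinitial in the piece. Suppose it is increasing;
    the other case is symmetric. For $0<\d<\k$ let
    $$d(\d)=\sup\bigcup_{q\in\Lambda_\d}Y_q.$$
    The map $d$ is continuous and strictly increasing and has the same supremum as $c$, so $c=d$ on a cub. But
    $\Lambda_\d$ has size $<\k$ and no last element, and the sets $Y_{[\d]/n}$ approach $d(\d)$ from above. So each
    $d(\d)$ is a small gap, contrary to $(*)$.
  \end{proofOf}

  Thus $B$ is a branch $b$. Each $I_{b(\a)}$ contains a tail of $(j_\d)$, whereas $\bigcap_{\a<\k}I_{b(\a)}=\es$. If $c$ were
  decreasing, it would therefore have the same infimum as $r^b$ and agree with $r^b$ on a cub, contrary to Claim 1 and $(*)$.
  So $c$ is increasing, and in the same way it agrees with $l^b$ on a cub $C'\subset C$. Given $\a<\k$, choose
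  $\d\in C'\cap S_{x\restriction\a}$. Then $l^b_\d$ is not a small gap, so $b(\d)$ is $y$-marked by Claim 1. The sets $S_s$ being
  disjoint, this means that $\ell_y(b(\a))=[x\rest\a]$. Now $xEy$ by Lemma~\ref{lem:Labels}(b).
\end{proof}

\begin{Lemma}\label{lem:Cont}
  Let $m_\xi$, $\xi<\k$, be elements of a structure $A$ in a countable relational vocabulary, and let $O_\xi\subset\k^\k$
  be clopen. Suppose that for every $x$ the substructure $A_x=\{m_\xi\mid x\in O_\xi\}$ has size $\k$. Then there is a continuous
  $F\colon\k^\k\to2^\k$ with $\A_{F(x)}\cong A_x$ for all $x$.
\end{Lemma}
\begin{proof}
  Enumerate $A_x$ in order type $\k$ by going through the $m_\xi$ with $x\in O_\xi$ and skipping repetitions. Let $F(x)$
  code the resulting structure on $\k$. An initial segment of $F(x)$ is determined by an initial segment of the
  enumeration. That in turn is determined by the truth values of fewer than $\k$ statements ``$x\in O_\xi$'', and
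  these are constant on a neighbourhood of $x$.
\end{proof}

\begin{Thm}\label{thm:DLO}
  $\ISO(\k,\dlo)$ is $\Sii$-complete.
\end{Thm}
\begin{proof}
  By Lemma~\ref{lem:Orders}(a)--(c) we have $xEy\iff J_x\cong J_y$. By (d) and Lemma~\ref{lem:Cont} the orders $J_x$
  can be coded continuously.
\end{proof}

\section{The Isomorphism Relation of Ehrenfeucht-Mostowski Models}

We show next that a strongly visible set stays visible across an isomorphism of Ehrenfeucht-Mostowski models, provided
that some invariant relation orders the indiscernibles.

Let $T$ be a theory in the vocabulary $\LL$. A \emph{template} for $T$ consists of a countable vocabulary
$\LL_1\supset\LL$, an $\LL_1$-theory $T_1\supset T$ with Skolem functions, and the type of a non-constant indiscernible
sequence in a model of $T_1$. For a linear order $J$, let $\EM(J)$ be the Skolem hull of an indiscernible sequence of that
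type indexed by $J$, which we identify with $J$. Let $M(J)$ be its $\LL$-reduct. If $J\subset J'$, then $\EM(J)$ is an elementary
submodel of $\EM(J')$. Each finite tuple from $M(J)$ has the form $\s(\bar s)$, where $\s$ is a tuple of $\LL_1$-terms,
possibly with dummy variables, and $\bar s$ is an increasing tuple from $J$.

\begin{Def}\label{def:Inv}
  $T$ has an \emph{invariant order} if there are a template, a $k$-tuple $a(v)$ of unary $\LL_1$-terms for some $k<\o$, and a
  binary relation $\prec$ on $M^k$ for each $M\models T$, such that the following hold for all thick $J$.
  \begin{itemize}
  \item[(O1)] Isomorphisms between models of $T$ preserve $\prec$.
  \item[(O2)] For distinct $s,t\in J$ we have $a(s)\prec a(t)$ in $M(J)$ if and only if $s<t$.
  \item[(O3)] Whether $\s(\bar s)\prec\tau(\bar t)$ holds in $M(J)$ depends only on $\s$, $\tau$ and the order type of $\bar s\bar t$.
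  \end{itemize}
\end{Def}

\begin{Lemma}\label{lem:Transfer}
  Suppose $T$ has an invariant order, $I$ and $J$ are thick, and $M(I)\cong M(J)$. If $S$ is strongly visible in $I$, then it is
  visible in $J$.
\end{Lemma}
\begin{proof}
  Let $N=M(J)$. We consider subsets $p$ of $N^k$, and write $p=\lim_{\xi<\g}p_\xi$ if their characteristic functions converge
  pointwise. For $b\in N^k$ let $p(b)=\{e\in N^k\mid b\prec e\}$.

  By an \emph{interval} we mean here a non-empty open convex subset of $\bar J$. An interval $O$ is \emph{free} for $p$ if
  $$\s(\bar s)\in p\iff\s(\bar t)\in p$$
  for all $k$-tuples of terms $\s$ and all increasing $\bar s,\bar t\in J^n$ such that, for each $i$, either $s_i=t_i$ or
  $s_i,t_i\in O$. Let $\Cr(p)$ be the set of points of $\bar J$ which lie in no interval free for $p$.

  \begin{claim}{1}
    \begin{itemize}
    \item[(a)] An interval is free for $p$ if and only if it is disjoint from $\Cr(p)$.
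    \item[(b)] If $p=\lim_{\xi<\g}p_\xi$ and an interval meets $\Cr(p)$, then it meets $\Cr(p_\xi)$ for all large $\xi<\g$.
    \item[(c)] If $b=\tau(\bar t)$, then every point of $\Cr(p(b))$ is a coordinate of $\bar t$.
    \end{itemize}
  \end{claim}
  \begin{proofOf}{1}
    (a) First, if $O_1$ and $O_2$ are free and intersect, then $O_1\cup O_2$ is free. To see this, let $\bar s,\bar t$ differ only
    inside $O_1\cup O_2$. In each of the two tuples move the coordinates lying in $O_1$ into $J\cap O_1\cap O_2$, keeping their order.
    This does not affect membership in $p$, and the new tuples differ only inside $O_2$.

    Now let $O$ be disjoint from $\Cr(p)$ and let $\bar s,\bar t$ differ only inside $O$. The coordinates in which they differ
    lie in a compact connected subset of $O$. This set is covered by finitely many free intervals, and so, by the previous
    paragraph, by a single one. Hence $O$ is free. The converse is immediate.

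    (b) An interval which is free for cofinally many $p_\xi$ is free for $p$. Now use (a).

    (c) By (O3), an interval containing no coordinate of $\bar t$ is free for $p(b)$.
  \end{proofOf}

  Let $f\colon M(I)\to N$ be an isomorphism, let $(i_\a)_{\a<\k}$ witness that $S$ is strongly visible in $I$, and put
  $b_\a=f(a(i_\a))$. Consider $e=f(\s(\bar t))\in N^k$. By (O1) and (O3), whether $f(a(i))\prec e$ depends only on the position of
  $i\in I$ relative to $\bar t$. For a limit ordinal $\d<\k$, the position of $i_\a$ is eventually constant as $\a$ approaches $\d$. So
  $$p_\d=\lim_{\a<\d}p(b_\a)$$
  exists. It follows that $\d\mapsto p_\d$ is continuous on the limit ordinals, and by (O2)
  $$b_\b\in p_\d\iff\d\le\b.\eqno(1)$$
  If $\d\in S$, take a strictly decreasing sequence $(i'_\xi)_{\xi<\k}$ in $I$ with infimum $\sup_{\a<\d}i_\a$. This point is not in
  $I$, so the eventual position of $i'_\xi$ relative to any $\bar t$ is the same as that of $i_\a$. Hence
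  $$p_\d=\lim_{\xi<\k}p\big(f(a(i'_\xi))\big)\quad\text{for }\d\in S.\eqno(2)$$

  \begin{claim}{2}
    There are a cub $C$ of limit ordinals, $n<\o$ and continuous maps $c_1,\dots,c_n\colon C\to\bar J$, each constant or strictly
    monotone, such that $\Cr(p_\d)=\{c_1(\d),\dots,c_n(\d)\}$ for all $\d\in C$.
  \end{claim}
  \begin{proofOf}{2}
    Applying Claim 1(b) to disjoint intervals, we see that if $p=\lim p_\xi$ and $|\Cr(p_\xi)|\le m<\o$ cofinally often, then
    $|\Cr(p)|\le m$. By Claim 1(c) there is $m$ with $|\Cr(p(b_\a))|\le m$ for unboundedly many $\a$. Hence there is a least $n$ such that
    the set of limit $\d$ with $|\Cr(p_\d)|\le n$ is unbounded. This set is closed, and after removing an initial segment we
    have a cub $C$ on which $|\Cr(p_\d)|=n$. List $\Cr(p_\d)$ as $c_1(\d)<\dots<c_n(\d)$.

    Let $\d$ be a limit point of $C$ and let $O_1<\dots<O_n$ be disjoint intervals around $c_1(\d),\dots,c_n(\d)$. For all large
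    $\g\in C\cap\d$ each $O_l$ meets $\Cr(p_\g)$, and so $c_l(\g)\in O_l$. Thus the maps $c_l$ are continuous.

    It remains to see that a continuous $c\colon C\to\bar J$ is constant or strictly monotone on a cub. For $z\in\bar J$ the sets
    $\{\d\mid c(\d)\le z\}$ and $\{\d\mid c(\d)\ge z\}$ are closed. If both are unbounded for some $z$, then $c=z$ on a cub. Otherwise,
    for each $\d$, the values of $c$ are eventually above $c(\d)$ or eventually below $c(\d)$. One alternative holds for unboundedly
    many $\d$, so by recursion we find an unbounded set on which $c$ is strictly monotone. By continuity $c$ is strictly monotone on the
    cub of limit points of that set.
  \end{proofOf}

  \begin{claim}{3}
    Some $c_l$ is strictly monotone.
  \end{claim}
  \begin{proofOf}{3}
    Otherwise $\Cr(p_\d)$ is the same finite set $F$ for all $\d\in C$. Write $b_\b=\tau_\b(\bar t_\b)$. As $\LL_1$ is countable, there
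    is an unbounded $A\subset\k$ on which $\tau_\b$ is constant and each coordinate of $\bar t_\b$ is either a fixed point of $F$ or stays in
    a fixed component of $\bar J\setminus F$. Take $\b<\d\le\b'$ with $\b,\b'\in A$ and $\d\in C$. By Claim 1(a) the components are free for
    $p_\d$. Changing $\bar t_\b$ into $\bar t_{\b'}$ one component at a time, we get $b_\b\in p_\d\iff b_{\b'}\in p_\d$. This contradicts (1).
  \end{proofOf}

  Let $c_l$ be strictly monotone and $\d\in S\cap C$. Suppose that $c_l(\d)$ has a neighbourhood base of size $<\k$. By (2), Claim 1(b)
  and the regularity of $\k$, there is a single $\xi$ such that $\Cr\big(p(f(a(i'_\xi)))\big)$ meets every neighbourhood of $c_l(\d)$. By
  Claim 1(c) this is a finite subset of $J$, so $c_l(\d)\in J$. Thus $c_l(\d)$ is not a small gap, and $c_l$ witnesses that $S$ is visible in $J$.
\end{proof}

\begin{Thm}\label{thm:Inv}
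  If $T$ has an invariant order, then $\ISO(\k,T)$ is $\Sii$-complete.
\end{Thm}
\begin{proof}
  We use the orders of Lemma~\ref{lem:Orders}. If $xEy$, then $J_x\cong J_y$ and so $M(J_x)\cong M(J_y)$. Conversely, if
  $M(J_x)\cong M(J_y)$, then $S(x)$ is visible in $J_y$ by Lemmas~\ref{lem:Orders}(b) and~\ref{lem:Transfer}, and so $xEy$. To code
  $M(J_x)$ continuously, apply Lemma~\ref{lem:Cont} to $M(J^*)$: list all expressions $\tau(\bar t)$ with $\bar t$ from $J^*$, and
  attach to each the clopen set $\{x\mid\bar t\subset J_x\}$.
\end{proof}

\section{Unstable Theories and Theories with OTOP or DOP}

We now construct invariant orders. In this section $\l=\beth_{(2^\o)^+}$. The templates come from the following consequence of the
Erd\H{o}s-Rado theorem, due to Morley and Shelah.

\begin{Fact}[see {\cite[Lemma 7.2.12]{TZ}}]\label{fact:Morley}
  Let $N$ be a structure with Skolem functions in a countable vocabulary $\LL_1$, and suppose $\l\subset N$. There is a template such that
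  for every finite linear order $K$, some elementary embedding $\EM(K)\to N$ maps $K$ into $\l$ preserving order.
\end{Fact}

If $T$ has OTOP, then by definition \cite[XII.4.1]{Sh} there is a partial type $q(\bar x,\bar y,\bar z)$ in finitely many variables with the
following property:
\begin{itemize}
\item[$(\dagger)$] some $N\models T$ contains tuples $a_s$, $s<\l$, such that $q(a_s,a_t,\bar z)$ is realized in $N$ if and only if $s<t$.
\end{itemize}
If $T$ is unstable, then $(\dagger)$ holds with $q$ a single formula and $\bar z$ empty.

\begin{Lemma}\label{lem:OTOP}
  If $(\dagger)$ holds, then $T$ has an invariant order.
\end{Lemma}
\begin{proof}
  Identify $\l$ with a subset of $N$. Expand $N$ by tuples of functions $a(v)$ and $c(v,v')$ such that $a(s)=a_s$ and $c(s,t)$ realizes
  $q(a_s,a_t,\bar z)$ for $s<t<\l$. Add Skolem functions and apply Fact~\ref{fact:Morley}. In a model $M$ let $e\prec e'$ if
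  $q(e,e',\bar z)$ is realized in $M$. Then (O1) is clear.

  Let $s,t\in J$. If $s<t$, then $c(s,t)$ witnesses $a(s)\prec a(t)$. If $s>t$, a witness would lie in $\EM(K)$ for a finite $K\ni s,t$, and
  its image in $N$ would contradict $(\dagger)$. This gives (O2). For (O3), suppose $\rho(\bar r)$ witnesses $\s(\bar s)\prec\tau(\bar t)$, and
  $\bar s'\bar t'$ has the order type of $\bar s\bar t$. As $J$ is dense and has no end points, there is $\bar r'$ such that $\bar s'\bar t'\bar r'$
  has the order type of $\bar s\bar t\bar r$. Then $\rho(\bar r')$ witnesses $\s(\bar s')\prec\tau(\bar t')$.
\end{proof}

For DOP we need a countable template, since $\k$ may equal $2^\o$. We use the basic calculus of forking in a monster model and write
$A\ind_BC$ for independence. An \emph{a-model} is a model which realizes all strong types over its finite subsets, and \emph{a-prime}
means prime among a-models. We write $p\perp A$ if $p$ is orthogonal to every type over $A$.

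\begin{Fact}[\cite{Sh}]\label{fact:DOP}
  Let $T$ be superstable.
  \begin{itemize}
  \item[(a)] (X.2.2) $T$ has DOP if and only if there are a-models $M_0\subset M_1\cap M_2$ with $M_1\ind_{M_0}M_2$, a model $M_3$ which is
    a-prime over $M_1\cup M_2$, and a non-algebraic type $p$ over $M_3$ with $p\perp M_1$ and $p\perp M_2$.
  \item[(b)] (IV, \S\S3--4) Over every set $A$ there is an a-prime model $N$. For every finite tuple $c$ from $N$ there is a finite
    $A'\subset A$ with $\stp(c/A')\vdash\tp(c/A)$. No uncountable set of tuples from $N$ is indiscernible over $A$.
  \item[(c)] (X.1.1) If $p$ is a stationary type over $C\supset A$, $p\perp A$ and $B\ind_AC$, then $p\perp A\cup B$.
  \end{itemize}
\end{Fact}

\begin{Lemma}\label{lem:DOP}
  If $T$ is superstable with DOP, then $T$ has an invariant order.
\end{Lemma}
\begin{proof}
  Take $M_0,\dots,M_3$ and $p$ as in Fact~\ref{fact:DOP}(a). Choose a finite tuple $c$ from $M_3$ such that $p$ does not fork over $c$ and its
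  restriction $p_c$ to $c$ is stationary. Choose finite $a\subset M_1$ and $b\subset M_2$ with $\stp(c/ab)\vdash\tp(c/M_1M_2)$, and a finite
  $d\subset M_0$ with $ab\ind_dM_0$. Adding $d$ to $a$ and $b$, and then $ab$ to $c$, we may assume that $d$ is a subtuple of $a$ and of $b$, and that
  these are subtuples of $c$. Then $a\ind_dM_2$ and $b\ind_dM_1$. In particular $a\ind_db$. Also $p_c$ is orthogonal to each of $a$, $b$ and $d$.

  \begin{claim}{1}
    If $w\in\{d,a,b\}$ and $e$ is a finite tuple with $e\ind_wab$, then $e\ind_wc$.
  \end{claim}
  \begin{proofOf}{1}
    Let $M$ be $M_0$, $M_1$ or $M_2$ according to whether $w$ is $d$, $a$ or $b$. Then $M\ind_wab$. Realize $\stp(e/w)$ by $e'\in M$. Both $e$ and $e'$ are
    independent from $ab$ over $w$, so they have the same strong type over $ab$. Choose $c'$ with $\stp(e'c'/ab)=\stp(ec/ab)$. All realizations of
    $\stp(c/ab)$ have the same type over $M_1M_2$, so they are all independent from $M_1M_2$ over $ab$. Hence $c'\ind_{ab}e'$, and so $c\ind_{ab}e$.
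    The claim follows by transitivity.
  \end{proofOf}

  A \emph{copy over $(a',b')$} is a tuple $c'$ with $\tp(a'b'c')=\tp(abc)$. Let $p_{c'}$ be the corresponding conjugate of $p_c$. Claim 1 and the
  orthogonality statements hold for all copies. Say that a copy $c'$ in a model $M$ is \emph{large} in $M$ if $M$ contains an uncountable Morley sequence of
  $p_{c'}$. Equivalently, for every countable $B\subset M$ the non-forking extension $p_{c'}|c'B$ is realized in $M$. Indeed, all but countably many members
  of a Morley sequence are independent from $B$ over $c'$, and the converse follows by recursion. For tuples from $M$ of the appropriate lengths define
  $$a'b'\prec a''b''\iff M\text{ contains a large copy over }(a',b'').$$
  This satisfies (O1).

  We choose a well-ordered sequence of finite tuples $g_i$. Let $A_i$ consist of $d$ and the $g_j$ with $j<i$. Each $g_i$ is chosen with
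  $g_i\ind_{B_i}A_i$, for the finite set $B_i\subset A_i$ indicated:
  \begin{itemize}
  \item first $a_s\models\stp(a/d)$ and $b_s\models\stp(b/d)$ for all $s<\l$, with $B_i=d$;
  \item then a copy $c_{st}$ over $(a_s,b_t)$ for all $s<t<\l$, with $B_i=a_sb_t$;
  \item finally $e_{stu}\models p_{c_{st}}$ for all $s<t<\l$ and $u<\l$, with $B_i=c_{st}$.
  \end{itemize}
  The second step is possible because $\tp(a_sb_t)=\tp(ab)$. Let $A$ be the union of all these tuples and let $N$ be a-prime over $A$.

  \begin{claim}{2}
    If $t<s<\l$, then no copy $c'$ over $(a_s,b_t)$ is large in $N$.
  \end{claim}
  \begin{proofOf}{2}
    Let $u<v<\l$, so that $(u,v)\ne(s,t)$. Put $w=a_s$ if $u=s$, $w=b_t$ if $v=t$, and $w=d$ otherwise. Then $a_sb_t\ind_wa_ub_v$. Applying Claim 1 first to
    $c'$ and then to $c_{uv}$ gives $c'\ind_wc_{uv}$. Since $p_{c'}\perp w$, Fact~\ref{fact:DOP}(c) gives $p_{c'}\perp c_{uv}$. Each $B_i$ is contained in some
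    $c_{uv}$, so $p_{c'}\perp B_i$ for all $i$.

    Suppose $Y$ is an uncountable Morley sequence of $p_{c'}$ in $N$. By induction on $i$ we shrink it to a Morley sequence of $p_{c'}|A_ic'$. If
    $c'\ind_{A_i}g_i$, then $g_i\ind_{B_i}A_ic'$, so orthogonality gives $g_i\ind_{A_ic'}Y$ and nothing needs to be removed. By superstability there are only
    finitely many other $i$. For each of them there is a finite $Y'\subset Y$ with $g_i\ind_{A_ic'Y'}Y$, and it suffices to remove $Y'$. Nothing is lost at limits,
    by finite character. In the end we have an uncountable set in $N$ which is indiscernible over $A$, contrary to Fact~\ref{fact:DOP}(b).
  \end{proofOf}

  Identify $\l$ with a subset of $N$ and expand $N$ by the functions $s\mapsto a_sb_s$, $(s,t)\mapsto c_{st}$ and $(s,t,u)\mapsto e_{stu}$. Add also functions
  $h_n$, $n<\o$, such that for every copy $c'$ which is not large in $N$, the extension of $p_{c'}$ to $c'\cup\{h_n(c')\mid n<\o\}$ without forking is omitted in $N$.
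  Add Skolem functions and apply Fact~\ref{fact:Morley}. The terms $a_vb_v$ play the role of $a(v)$ in Definition~\ref{def:Inv}.

  Let $J$ be thick and $s,t\in J$. If $s<t$, then in $M(J)$ the tuple $c_{st}$ is a copy over $(a_s,b_t)$ and $\{e_{stu}\mid u\in J\}$ is a Morley sequence of
  $p_{c_{st}}$, as one sees by embedding finitely generated parts into $N$. So $a_sb_s\prec a_tb_t$. Suppose $s>t$ and $c'$ is a copy over $(a_s,b_t)$ which is large in
  $M(J)$. Then some $e$ in $M(J)$ realizes the non-forking extension of $p_{c'}$ to $c'\cup\{h_n(c')\mid n<\o\}$. Choose a finite $K\ni s,t$ with $c'$ and $e$ in
  $\EM(K)$. Embedding $\EM(K)$ into $N$ contradicts Claim 2 and the choice of the $h_n$. This proves (O2).

  Property (O3) follows as in Lemma~\ref{lem:OTOP} once we know the following.

  \begin{claim}{3}
    If the copy $\s(\bar t)$ is large in $M(J)$ and $\bar t'$ has the order type of $\bar t$, then $\s(\bar t')$ is large in $M(J)$.
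  \end{claim}
  \begin{proofOf}{3}
    Take an uncountable Morley sequence of $p_{\s(\bar t)}$. By the $\Delta$-system lemma and the countability of $\LL_1$, after enlarging $\bar t$ (and $\bar t'$
    accordingly) we may assume that it consists of tuples $\tau(\bar t,\bar w_i)$, $i<\o_1$, where the $\bar w_i$ are disjoint from each other and from $\bar t$, and
    have the same order type over $\bar t$. We show:
    \begin{itemize}
    \item[$(*)$] if $K\supset\bar t$ is finite and $\bar w$ is disjoint from $K$ and has this order type over $\bar t$, then $\tau(\bar t,\bar w)$ realizes
      $p_{\s(\bar t)}|M(K)$.
    \end{itemize}
    Since $M(K)$ is countable, the conclusion holds for some $\bar w_i$ disjoint from $K$. The type of $\tau(\bar t,\bar w)$ over $M(K)$ depends only on the order type of
    $\bar w$ over $K$. Any two of the order types allowed in $(*)$ are linked by finitely many steps, each of which exchanges a coordinate $w$ of $\bar w$ with an adjacent
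    point $z\in K\setminus\bar t$. Suppose such a step changes the truth value of an $\LL$-formula $\psi(\tau(\bar t,\bar w),\rho(K))$. Fix all points except $w$ and $z$, and
    let these two range over the interval of $J$ left between their neighbours. The first argument of $\psi$ then depends only on $w$, the second only on $z$, and for $w\ne z$
    the formula or its negation holds exactly when $w<z$. This contradicts stability, and $(*)$ follows.

    By indiscernibility and the density of $J$, $(*)$ holds for $\bar t'$ too. By finite character it then holds for countable $K\supset\bar t'$. Since $J$ is thick, for each
    such $K$ there is a tuple $\bar w$ disjoint from $K$ with the required order type over $\bar t'$. Every countable subset of $M(J)$ lies in some such $M(K)$, so $\s(\bar t')$ is large.
  \end{proofOf}
  This completes the proof.
\end{proof}

\begin{Thm}\label{thm:Main}
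  If $T$ is unstable, has OTOP, or is superstable with DOP, then every $\Sii$ equivalence relation is continuously reducible to $\ISO(\k,T)$. In particular
  $\ISO(\k,T)$ is $\Sii$-complete.
\end{Thm}
\begin{proof}
  By Lemmas~\ref{lem:OTOP} and~\ref{lem:DOP} and Theorem~\ref{thm:Inv}.
\end{proof}

The theorem applies for instance to the random graph, to real closed fields and to atomless Boolean algebras.

\begin{Cor}\label{cor:Gap}
  Suppose $T$ is not strictly stable.
  \begin{itemize}
  \item[(a)] If $T$ is not classifiable, then $\ISO(\k,T)$ is $\Sii$-complete and not $\Dii$, and $\ISO(\k,T')$ is continuously reducible to it for every theory $T'$.
  \item[(b)] If $\k>2^\o$, then $\ISO(\k,T)$ is $\Dii$ if and only if $T$ is classifiable, and it is $\Sii$-complete if and only if $T$ is not classifiable.
  \end{itemize}
\end{Cor}
\begin{proof}
  We use two results from \cite{FHK}: there is a $\Sii$ set which is not $\Dii$, and for $\k>2^\o$ the isomorphism relation of a classifiable theory is $\Dii$. Collapsing such
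  a set to one class gives a $\Sii$ equivalence relation which is not $\Dii$. Borel preimages of $\Dii$ sets are $\Dii$, so no $\Sii$-complete relation is $\Dii$. The rest is
  Theorem~\ref{thm:Main}.
\end{proof}

Part (a) gives the conjectured reduction of classifiable to non-classifiable theories at every $\k$, whenever the target is not strictly stable.

\section{The Isomorphism Relation of a Theory of Abelian Groups}

In this section $p$ is a fixed prime. Let $T_p$ be the theory of torsion-free abelian groups $G$ which are divisible by every prime other than $p$ and have $G/pG$
infinite. It is complete by Szmielew's theorem. For the model theory of modules we refer to \cite{Pre}.

\begin{Lemma}\label{lem:Tp}
  $T_p$ is strictly stable and has neither DOP nor OTOP.
\end{Lemma}
\begin{proof}
  Modules are stable. The definable subgroups $p^nG$ form a chain with infinite indices, so $T_p$ is not superstable. A stable theory with DOP has a non-algebraic type
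  orthogonal to a model \cite[X.2.2]{Sh}, hence to $\es$. No theory of modules has such a type \cite[Corollary 6.21]{Pre}.

  Suppose $T_p$ has OTOP. Take $q$ and the template from the proof of Lemma~\ref{lem:OTOP}, and work in $M(\R)$. For $s<t$ the tuple $v(s,t)=(a(s),a(t),c(s,t))$ realizes $q$.
  For $s'<t<s<t'$ let
  $$w=v(s,t')+v(s',t)-v(s',t').$$
  Let $H$ be a subgroup defined by a positive primitive formula. If $v(s,t')\in H$, then by indiscernibility all three terms are in $H$, so $w\in H$. Conversely, if $w\in H$, this
  holds for all quadruples $s'<t<s<t'$. Varying $t$ alone shows that $v(s',t)-v(s',t_1)\in H$ whenever $s'<t<t_1$. Taking $t_1=t'$ gives $v(s,t')\in H$.

  So $w$ and $v(s,t')$ satisfy the same positive primitive formulas. By the Baur-Monk theorem they have the same type, so $w$ realizes $q$. But $w$ begins with $(a(s),a(t))$ and $s>t$.
  This contradicts (O2).
\end{proof}

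We first code the labelled tree $(U,\ell_x)$ into a vector space with countably many operators, and then code that into a group.

\begin{Def}
  Let $Z=\{(u,\a)\mid u\in U,\ \a\le\hgt u\}$. For $z=(u,\a)$ let $\ell_x(z)=(\hgt u,\ell_x(u),\a)$. There are $\k$ possible values $i$ of these labels. Assign to them pairwise disjoint
  stationary sets $R_i\subset\k$ of ordinals of cofinality $\o$. Let $X^*$ be the disjoint union of $Z$, $Z\times\k$ and the set of pairs $(z,\eta)$ with $z\in Z$ and
  $\eta\colon\o\to\k$ strictly increasing. Then $|X^*|=\k$. Let $X_x\subset X^*$ consist of $Z$, $Z\times\k$ and those $(z,\eta)$ for which $\sup\eta\in R_{\ell_x(z)}$.

  Consider the following partial maps on $X^*$:
  \begin{itemize}
  \item the identity map on each of the three parts,
  \item $(u,\a)\mapsto(u,\hgt u)$ and $(u,\a)\mapsto(u\rest\a,\a)$ on $Z$,
  \item $(z,\xi)\mapsto z$ on $Z\times\k$,
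  \item $(z,\eta)\mapsto(z,\eta(n))$ on the third part, for each $n<\o$.
  \end{itemize}
  Let $F_n$, $n<\o$, list the linear operators on $\Q^{(X^*)}$ which they induce, with value $0$ on the basis vectors outside their domains. Each $F_n$ maps $V_x=\Q^{(X_x)}$ into itself.
\end{Def}

\begin{Lemma}\label{lem:Lin}
  If $xEy$, then some bijection $X_x\to X_y$ induces an isomorphism $V_x\to V_y$ commuting with all $F_n$. If some injective linear $g\colon V_x\to V_y$ commutes with all $F_n$, then $xEy$.
\end{Lemma}
\begin{proof}
  The bijection is obtained by applying the translation of Lemma~\ref{lem:Labels}(a) to the coordinate in $U$.

  Let $g$ be as in the second statement. It maps the span of each of the three parts of $X_x$ into the span of the corresponding part of $X_y$.

  \begin{claim}{1}
    If $z\in Z$ and $z'\in\supp g[z]$, then $\ell_y(z')=\ell_x(z)$.
  \end{claim}
  \begin{proofOf}{1}
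    Since $g$ commutes with $(z,\xi)\mapsto z$, for every $\xi<\k$ there is $m(\xi)<\k$ with $(z',m(\xi))\in\supp g[(z,\xi)]$. On some unbounded $A\subset\k$ the function $m$ is constant or
    strictly increasing. Choose a limit point $\d\in R_{\ell_x(z)}$ of $A$. In the second case choose it so that also $\sup m[A\cap\d]=\d$, which holds on a cub. Let $\eta\colon\o\to A$ be strictly
    increasing with supremum $\d$. Then $(z,\eta)\in X_x$.

    For each $n$, since $g$ commutes with evaluation at $n$, there is $(z',\rho)\in\supp g[(z,\eta)]$ with $\rho(n)=m(\eta(n))$. The support is finite, so one $\rho$ works for infinitely many $n$.
    As $\rho$ is strictly increasing, $m$ is not constant on $A$, and so $\sup\rho=\d$. Now $(z',\rho)\in X_y$ gives $\d\in R_{\ell_y(z')}$. The sets $R_i$ are disjoint, so the labels are equal.
  \end{proofOf}

  By Claim 1, for $\a\le\b$ we can write $g[(0_\b,\a)]=\sum_uq_u[(u,\a)]$, where $u$ ranges over nodes of $U_\b$ with $\ell_y(u)=[x\rest\b]$. Let $w_{\b\a}$ be the formal sum
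  $\sum_uq_u[u]\in\Q^{(U_\b)}$. Since $g$ commutes with the two maps on $Z$, we have $w_{\b\a}=w_{\b\b}$ and $w_{\b\a}\rest\a=w_{\a\a}$. So $(w_{\a\a})_{\a<\k}$ is a branch of $(\Q^{(U_\a)})_{\a<\k}$.
  Its terms are non-zero because $g$ is injective. By Lemma~\ref{lem:Finite} there is a branch $b$ of $U$ with $b(\a)\in\supp w_{\a\a}$ for all large $\a$. For these $\a$ we have
  $\ell_y(b(\a))=[x\rest\a]$, so $xEy$ by Lemma~\ref{lem:Labels}(b).
\end{proof}

\begin{Thm}\label{thm:Groups}
  $\ISO(\k,T_p)$ is $\Sii$-complete. In particular, so is the isomorphism of torsion-free abelian groups of size $\k$.
\end{Thm}
\begin{proof}
  Let $\Z_p\subset\Q_p$ be the $p$-adic integers and numbers, and choose $\pi,\pi_n,\pi'_n\in\Z_p$, $n<\o$, algebraically independent over $\Q$. Inside $\Q_p^{(X_x)}$ define
  $$P_x=V_x+\pi V_x+\sum_{n<\o}\{\pi_nv+\pi'_nF_nv\mid v\in V_x\},\qquad G_x=P_x\cap\Z_p^{(X_x)}.$$
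  Then $P_x$ is a vector space over $\Q$ spanned by $G_x$. The group $G_x$ has size $\k$, is torsion-free, and is divisible by the primes other than $p$. It contains $\Z^{(X_x)}$, and
  $p^mG_x=G_x\cap p^m\Z_p^{(X_x)}$. Hence $G_x=\Z^{(X_x)}+p^mG_x$ for all $m$, and $G_x/pG_x\cong(\Z/p\Z)^{(X_x)}$. So $G_x\models T_p$.

  If $xEy$, the bijection of Lemma~\ref{lem:Lin} induces an isomorphism $G_x\cong G_y$. Conversely, let $h\colon G_x\to G_y$ be an isomorphism. Let $g\colon\Q_p^{(X_x)}\to\Q_p^{(X_y)}$ be the
  $\Q_p$-linear map which agrees with $h$ on the basis. The homomorphism $h-g\colon G_x\to\Z_p^{(X_y)}$ vanishes on $\Z^{(X_x)}$, so its values are divisible by every $p^m$ in $\Z_p^{(X_y)}$.
  Therefore $g$ extends $h$. In particular $g$ maps $P_x$ injectively into $P_y$.

  The coordinates of elements of $P_y$ are rational polynomials of degree at most $1$ in $\pi,\pi_n,\pi'_n$. For $v\in V_x$ both $gv$ and $\pi gv=g(\pi v)$ are in $P_y$, so the coordinates of $gv$
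  have degree $0$. That is, $gv\in V_y$. Further,
  $$\pi_ngv+\pi'_ngF_nv=g(\pi_nv+\pi'_nF_nv)\in P_y,$$
  and comparing the coefficients of $\pi_n$ and $\pi'_n$ gives $gF_nv=F_ngv$. By Lemma~\ref{lem:Lin}, $xEy$.

  Finally, define $G^*$ from $X^*$ in the same way. It has size $\k$. As $1,\pi,\pi_n,\pi'_n$ are linearly independent over $\Q$, an element of $G^*$ belongs to $G_x$ if and only if its support is
  contained in $X_x$. This is a clopen condition on $x$, so Lemma~\ref{lem:Cont} gives a continuous reduction.
\end{proof}

The theories $T_p$ and $T_{\o+\o}$ are both strictly stable with NDOP and NOTOP. The first is $\Sii$-complete in ZFC, while the second can be forced not to be. A characterization of the provably
complete strictly stable theories will therefore need a dividing line other than those of the Main Gap.

\end{document}
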